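# Skew-invariant varieties of split rational maps in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Medvedev and Scanlon classified the skew-invariant varieties of coordinatewise polynomial maps in characteristic zero. We prove a classification for coordinatewise non-special rational maps in every characteristic, allowing wild ramification and inseparability. Up to Galois coverings of bounded degree, skew-iteration and Frobenius, every skew-periodic curve comes from one skew-twist of the $N$-th iterate, where $N$ depends only on the degree. In particular, periods are bounded in terms of the degree alone, which is new even over $\mathbb C$. We also describe the decompositions of iterates of non-special rational functions, extend Ritt's theorem on commuting functions to positive characteristic, and prove an orbit intersection theorem for non-special complex rational functions.

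## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p\ge0$, and $\sigma$ is any automorphism of $k$, possibly the identity. Put $\mathcal Q=p^{\mathbb Z}$ if $p>0$ and $\mathcal Q=\{1\}$ if $p=0$. For a rational function $f$, write $f^\sigma$ for the result of applying $\sigma$ to its coefficients, and $f^{(q)}$ for the result of raising them to the power $q\in\mathcal Q$. For integers $i\le j$ put
$$f^{[i,j]}=f^{\sigma^{j-1}}\circ\cdots\circ f^{\sigma^i},\qquad f^{\lozenge n}=f^{[0,n]}.$$

An irreducible subvariety $X\subset(\mathbb P^1)^n$ is *skew-periodic* for $(f_1,\dots,f_n)$ if $(f_1^{\lozenge m},\dots,f_n^{\lozenge m})(X)=X^{\sigma^m}$ for some $m\ge1$. The least such $m$ is its *period*. The components of skew-invariant varieties are exactly the skew-periodic varieties. An irreducible curve is *dominant* if no coordinate is constant on it.

Let $f\in k(x)$ have separable degree at least $2$. We call $f$ *special* if
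$$f\circ\pi=\pi^\sigma\circ\varphi, \tag{1}$$
where $\pi$ is a nonconstant rational function on a group $\mathbb G$ equal to $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve, and $\varphi:\mathbb G\to\mathbb G^\sigma$ is an isogeny followed by a translation. Otherwise $f$ is *non-special*. Over $(\mathbb C,\mathrm{id})$, the special maps are the conjugates of power maps and $\pm$Chebyshev polynomials, and the Lattès maps. In characteristic zero, the non-special polynomials are the disintegrated polynomials of [MS].

### Previous results

* Medvedev and Scanlon [MS, Theorems 6.22 and 6.24] classified skew-invariant curves for non-special *polynomials in characteristic zero*. The reduction from varieties to curves is known in general by model theory [CHP, M].
* Pakovich [P1, P2] described invariant curves and semiconjugacies for non-special rational maps over $\mathbb C$, with $\sigma=\mathrm{id}$.
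* Ghioca and Nguyen [GN] bounded the periods of dominant periodic curves in terms of the degree for complex polynomials. Using a theorem of Beaumont [B], Pakovich [P4] recently bounded them for each *fixed* pair of non-special complex rational maps. He notes that a bound depending only on the degree is not known.
* Decompositions of iterates were described by Zieve and Müller [ZM] for complex polynomials, and by Pakovich [P3] for *tame* complex rational maps. These are the maps for which every non-diagonal component of $f(x)=f(y)$ has genus at least $2$. Orbit intersections were treated for the same two classes [GTZ, P3].
* Ritt's theorem on commuting complex rational functions [R] was extended to polynomials of degree prime to $p$ by Dorfer and Woracek [DW].

### New results

For each $d\ge2$ there is an integer $N=N(d)\ge 1$, **independent of $k$, $p$ and $\sigma$**, for which the following statements hold.

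**Theorem A.** *To every non-special $f$ of separable degree $d$ one can attach a Galois covering $\pi_f:\mathbb P^1\to\mathbb P^1$ of degree at most $N$ and a rational function $F$ with $f\circ\pi_f=\pi_f^\sigma\circ F$, with the following properties. Let $f,g$ be non-special of separable degree $d$, with attached pairs $(\pi_f,F)$ and $(\pi_g,G)$.*

*(a) A dominant curve $C\subset\mathbb P^1\times\mathbb P^1$ is $(f,g)$-skew-periodic if and only if there are $i\in\mathbb Z$, $q\in\mathcal Q$ and rational functions $A,B$ with*
$$F^{[i,i+N]}=A\circ B,\qquad G^{\lozenge N}=\big(B^{\sigma^N}\circ A\big)^{(q)}, \tag{2}$$
*such that, with $l=\min(i,0)$, the curve $C$ is the image of*
$$t\longmapsto\Big(\pi_f\big(F^{[l,0]}(t)\big),\ \pi_g\big(B(F^{[l,i]}(t))^q\big)\Big). \tag{3}$$

*(b) The period of every such curve divides $N$. At most $N$ such curves have prescribed separable and inseparable degrees over the two factors.*

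*(c) If $h$ is any nonconstant rational function and $(f,h)$ has a dominant skew-periodic curve, then $h$ is non-special and has the same separable and inseparable degrees as $f$.*

**Theorem B.** *Let $f_1,\dots,f_n$ be nonconstant rational functions, let $I$ be the set of indices of the non-special ones, and let $X$ be skew-periodic. There is a partition $I=I_0\sqcup\dots\sqcup I_u$, with $I_0$ possibly empty, such that*
$$X=\{a\}\times C_1\times\dots\times C_u\times Y.$$
*Here $a\in(\mathbb P^1)^{I_0}$, the variety $Y$ involves only the coordinates outside $I$, and $C_j\subset(\mathbb P^1)^{I_j}$ is a dominant skew-periodic curve. For $j\geq 1$, the maps indexed by $I_j$ have a common separable degree $d_j$, and the period of $C_j$ divides $N(d_j)$.*

The product decomposition is known, and we give a direct proof of it. The period bound, which is independent of $n$, is new. The main steps are the next two theorems, which are also new over $\mathbb C$.

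**Theorem C.** *Let $f$ be separable and non-special of degree $d$. If $f^{\lozenge n}=A\circ B$, then there are $0\le i\le j\le n$ with $j-i\le N$, and rational functions $A',B'$, such that*
$$B=B'\circ f^{\lozenge i},\qquad A'\circ B'=f^{[i,j]},\qquad A=f^{[j,n]}\circ A'.$$

**Theorem D.** *There is $r=r(d)$ with the following property. Let $f$ be separable and non-special of degree $d$, and let $a,b$ be nonconstant rational functions on a curve of genus at most $1$. If $f^{\lozenge n}\circ a=f^{\lozenge n}\circ b$ for some $n$, then $f^{\lozenge r}\circ a=f^{\lozenge r}\circ b$.*

Theorem D is a uniform geometric counterpart of the arithmetic cancellation theorem of [BMS]. In the two applications below, $\sigma=\mathrm{id}$.

**Corollary E.** *Let $f\in k(x)$ be non-special of separable degree $d$, and let $g\in k(x)\setminus k$ commute with $f$. Then for some $1\le m\le N$ and $n\ge0$ one of the following holds.*

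1. *$g^{\circ m}=f^{\circ n}$.*
2. *After a simultaneous Möbius conjugation, $g^{\circ m}=(f^{\circ n})^q$ for some $q\in\mathcal Q\setminus\{1\}$, and $f,g$ are defined over the finite field $\{c\in k:c^q=c\}$.*

*If $f$ and $g$ are separable, the first alternative holds.*

**Corollary F.** *Let $f,g\in\mathbb C(x)$ have degree at least $2$, with $f$ non-special. If an orbit of $f$ has infinite intersection with an orbit of $g$, then $f$ and $g$ have a common iterate.*

Our constants come from compactness and are not explicit. For polynomials in characteristic zero, the earlier work gives more explicit bounds. We do not classify the factor $Y$ in Theorem B.

The proof does not use Ritt's decomposition theory. It rests on a genus inequality for composita of function fields (Lemma 2). The use of Galois closures of genus at most one and of Möbius symmetry groups follows ideas of Pakovich [P1, P2], and $\pi_f$ is an analogue of his orbifold covering.

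## 2. Preliminaries

Clearly $f$ is special if and only if $f^\sigma$ is. Also, if $h$ is special and $f\circ\pi=\pi^\sigma\circ h$ with $\pi$ nonconstant, then $f$ is special.

### Removing inseparability

Write $f=f_0^Q$, where $f_0$ is separable and $Q$ is the inseparable degree of $f$. Put $\tau(c)=\sigma(c)^{1/Q}$. On $k$-points we have $\sigma^{-1}\circ f=\tau^{-1}\circ f_0$. So, for maps with a common inseparable degree, passing from $(f,\sigma)$ to $(f_0,\tau)$ changes neither the skew-periodic varieties nor their periods.

It does not change specialness either. In (1), the map $\varphi$ has inseparable degree $Q$. It is therefore a separable map $\varphi_0:\mathbb G\to\mathbb G^\tau$ of the same kind followed by the relative Frobenius, and (1) is the $Q$-th power of $f_0\circ\pi=\pi^\tau\circ\varphi_0$. The converse follows by taking $Q$-th powers.

We may also take $\pi$ separable in (1). Indeed, if $\pi=\pi_0^q$, then $f^{(1/q)}\circ\pi_0=\pi_0^\sigma\circ\varphi$, and we apply the automorphism $c\mapsto c^q$ of $k$ to all the data.

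### Symmetries

For $f$ separable of degree $d\ge2$, let $\Sigma(f)\subset \mathrm{PGL}_2(k)$ be the group of Möbius substitutions that preserve both subfields $k(f)$ and $k(f^{\lozenge2})$ of $k(x)$.

**Lemma 1.** *There is $s=s(d)$ such that $|\Sigma(f)|\le s$ whenever $f$ is non-special.*

*Proof.* The set $\Sigma(f)$ is defined by a formula in the language of rings that depends only on $d$, with the coefficients of $f$ and $f^\sigma$ as parameters. By quantifier elimination for algebraically closed fields, it is constructible, and it is either infinite or of cardinality bounded in terms of $d$ alone.

Suppose it is infinite. A constructible subgroup is closed, so $\Sigma(f)$ has positive dimension. After replacing $f$ by $\lambda^\sigma\circ f\circ\lambda^{-1}$ for a Möbius map $\lambda$, we may assume it contains the group $\mathbb G$ of all scalings or of all translations. Identify $\mathbb G$ with its open orbit, and put $S=\mathbb P^1\setminus\mathbb G$.

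The equivalence relation $f(u)=f(v)$ on $\mathbb G(k)$ is $\mathbb G$-invariant. Its classes are therefore the cosets of a subgroup, which has order $d$ because $f$ is separable. Hence $f=\nu\circ\varphi$, where $\nu$ is Möbius and $\varphi$ is $x^d$ or a separable additive polynomial, respectively. So the ramification locus of $f$, and that of $f^\sigma$, is exactly $S$. The same argument applies to $f^{\lozenge2}$.

If $f(u)\in S$, then $u$ is ramified for $f^\sigma\circ f$, so $u\in S$. Thus $\nu^{-1}(S)=\varphi(f^{-1}(S))\subset S$. It follows that $\nu=cx^{\pm1}$ in the first case and $\nu=ax+b$ in the second. So $f$ is special. ∎

We use Dickson's classification (see [VM]). A finite subgroup of $\mathrm{PGL}_2(k)$ is cyclic, dihedral, $A_4$, $S_4$, $A_5$, $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ of a finite field, or conjugate to a group $V\rtimes H$ of maps $ax+b$, with $V$ its group of translations and $H$ cyclic. We need two consequences.

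**(D1)** *In a finite subgroup of $\mathrm{PGL}_2(k)$, a normal subgroup with non-cyclic quotient of order greater than $6$ is abelian.* In $V\rtimes H$, a normal subgroup either lies in $V$ or contains $V$, as one sees by taking commutators with $V$. In the other groups, non-abelian normal subgroups have index at most $6$.

**(D2)** *A finite abelian subgroup of order greater than $4$ has abelian centralizer in $\mathrm{PGL}_2(k)$.* Such a subgroup contains a nontrivial unipotent element or a semisimple element of order greater than $2$. The centralizer of that element is a conjugate of $\mathbb G_a$ or $\mathbb G_m$.

## 3. Towers of genus at most one

Let $\Omega$ be a separable closure of $k(x)$. A *function field* will mean a subfield $E\subset\Omega$, finitely generated over $k$, with $\Omega/E$ separable algebraic. Automorphisms of $\Omega$ are assumed to map $k$ onto $k$, but need not fix it pointwise. They preserve degrees and genera.

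Put $\mu(E)=[E(x):E]/[E(x):k(x)]$. Then $\mu(E)=[E':E]\,\mu(E')$ whenever $E\subset E'$. Define
$$e(E)=\big(2\operatorname{genus}(E)-2\big)\,\mu(E).$$

**Lemma 2.** *If $E\subset E'$, then $e(E)\le e(E')$. If $E\subset E'\cap E''$, then*
$$e(E'E'')\le e(E')+e(E'')-e(E).$$

*Proof.* The Riemann–Hurwitz formula gives $e(E')-e(E)=\mu(E')\deg\mathfrak D(E'/E)\ge0$, where $\mathfrak D$ is the different.

Next, $\mathfrak D(E'E''/E')$ is at most the pullback of $\mathfrak D(E''/E)$. To see this, complete at a place of $E'E''$ and write $\mathcal O_{E''}=\mathcal O_E[b]$. Let $h$ and $h_1$ be the minimal polynomials of $b$ over the completions of $E$ and $E'$. The local different of $E'E''/E'$ divides $h_1'(b)$. Since $h_1\mid h$, this divides $h'(b)$, which generates the local different of $E''/E$. Taking degrees gives $e(E'E'')-e(E')\le e(E'')-e(E)$. ∎

Call a subfield of $\Omega$ *flat* if it contains a function field and every function field in it has genus at most $1$. A directed union of function fields of genus at most $1$ is flat.

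**Lemma 3.** *If $\Lambda$ is flat and not finitely generated over $k$, there is a largest flat field $\Lambda^*$ containing $\Lambda$.*

*Proof.* It suffices to show that the compositum of two flat fields $\Lambda',\Lambda''\supset\Lambda$ is flat. Take function fields $E'\subset\Lambda'$, $E''\subset\Lambda''$ and $E\subset\Lambda$. By Lemma 2,
$$e(E'E'')\le e(E'E)+e(E''E)-e(E)\le2\mu(E).$$
We can make $\mu(E)$ arbitrarily small, so $e(E'E'')\le0$. ∎

We call $\Lambda^*$ the *hull* of $\Lambda$. Hulls commute with automorphisms of $\Omega$. If $\Lambda\subset\Lambda'$ and $\Lambda'$ is flat, then $\Lambda'^*=\Lambda^*$.

A *system of degree $d\ge2$* is a pair $(\alpha,L)$, where $\alpha$ is an automorphism of $\Omega$, $L=k(x)$ is a rational function field, and $\alpha L\subset L$ has index $d$. Then $\alpha x=f(x)$ for a separable $f$ of degree $d$. We call the system special if $f$ is special for $\sigma=\alpha|_k$. This does not depend on the generator $x$. Put
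$$x_i=\alpha^ix,\qquad L_i=k(x_i),\qquad\Lambda=\bigcup_{i\in\mathbb Z}L_i.$$
Then $x_{i+1}=f^{\sigma^i}(x_i)$ and $L_{i+1}\subset L_i$. We call $\Lambda$ the *tower* of the system. Conversely, a sequence in $\Omega$ with this recurrence and $x_0=x$ gives a system: extend $\sigma$ and the shift $x_i\mapsto x_{i+1}$ to $\Omega$.

We have $\mu(\alpha E)=d\,\mu(E)$ for every function field $E$. Call $E$ *stable* if $\alpha E\subset E$. In that case $[E:\alpha E]=d$ and $d\,e(E)=e(\alpha E)\le e(E)$. So stable fields have genus at most $1$.

If a stable field $E\supset L$ has genus $1$, then $(\alpha,L)$ is special, because every nonconstant morphism of elliptic curves is an isogeny followed by a translation. The same conclusion holds if $E\supset L$ is rational and $(\alpha,E)$ is special.

**Proposition 4.** *Let $(\alpha,L)$ be a system of degree $d$ with tower $\Lambda$. Let $Z=Z(\alpha,L)$ be the largest Galois extension of $L$ inside $\Lambda^*$.*

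1. *We have $\alpha Z\subset Z$ and $\Lambda^*=\bigcup_n\alpha^{-n}Z$.*
2. *If the system is non-special, then all function fields in $\Lambda^*$ are rational, and $[Z:L]\le s(d)$.*
3. *The system is special if and only if $\Lambda^*$ is Galois over some function field. In particular, specialness depends only on the hull.*

*Proof of 1.* The automorphism $\alpha$ preserves $\Lambda^*$. The field $\alpha Z$ is Galois over $L_1$, so $L\cdot\alpha Z$ is Galois over $L$. Hence $\alpha Z\subset Z$.

The group $\operatorname{Gal}(\Omega/\Lambda)$ preserves $\Lambda^*$, so $\Lambda^*/\Lambda$ is Galois. The minimal polynomial over $\Lambda$ of any $t\in\Lambda^*$ thus splits in $\Lambda^*$. Its coefficients lie in some $L_{-n}$, and its splitting field over $L_{-n}$ lies in $\alpha^{-n}Z$.

*Proof of 2.* Suppose first that $\Lambda^*$ contains a function field of genus $1$. By part 1, it contains one that is Galois over $L$. Choose such an $E$ of least degree. The translations in $\operatorname{Gal}(E/L)$ form a normal subgroup whose fixed field has genus $1$. By minimality this subgroup is trivial. Hence $\operatorname{Gal}(\alpha E/L_1)$ also contains no nontrivial translation.

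The field $E\cdot\alpha E\subset\Lambda^*$ has genus $1$. It is therefore Galois over $E$, and its Galois group $H$ consists of translations. The group $H$ fixes $L_1$, so it preserves $\alpha E$. It acts on $\alpha E$ by translations, hence trivially. Thus $\alpha E\subset E$, and the system is special.

Now suppose that all function fields in $\Lambda^*$ are rational and that $Z/L$ is infinite. Then $Z^*=\Lambda^*$. Since $\operatorname{Gal}(\Omega/L)$ preserves $Z$, it preserves $\Lambda^*$. So $\Lambda^*$ is Galois over $L$, and hence over every $L_n$. Put $\Gamma_n=\operatorname{Gal}(\Lambda^*/L_n)$. Its finite quotients embed in $\mathrm{PGL}_2(k)$.

The infinite group $\Gamma_n$ has an open abelian subgroup. Indeed, if all its finite quotients of order greater than $6$ are cyclic, it is abelian. Otherwise, the kernel of a non-cyclic quotient of order greater than $6$ is abelian by (D1).

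Two open abelian subgroups both centralize their intersection, which is infinite. By (D2), applied in all large finite quotients, they generate an abelian group. Hence $\Gamma_n$ has a largest open abelian subgroup $\Delta_n$.

Since $\Gamma_0$ is open in $\Gamma_1$, we have $\Delta_0\subset\Delta_1=\alpha\Delta_0\alpha^{-1}$. So the fixed field $E\supset L$ of $\Delta_0$ is stable. For each $n\ge2$, the extension $E/\alpha^nE$ is abelian of degree $d^n$, and its Galois group preserves $\alpha E$ and $\alpha^2E$. By Lemma 1, $(\alpha,E)$ is special, and so is $(\alpha,L)$.

Thus, if $(\alpha,L)$ is non-special, then $Z$ is a rational function field and $(\alpha,Z)$ is a non-special system. The group $\operatorname{Gal}(Z/L)$ preserves $\alpha Z$ and $\alpha^2Z$, because they are Galois over subfields of $L$. Lemma 1 gives $[Z:L]\le s$.

*Proof of 3.* Suppose the system is non-special and $\Lambda^*$ is Galois over a function field. By parts 1 and 2, it is Galois over the function field $T=\alpha^{-n}Z$ for some $n\geq 0$. But $(\alpha,T)$ is a non-special system with hull $\Lambda^*$, which contradicts part 2.

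Conversely, suppose (1) holds with $\pi$ separable. Let $\Lambda'$ be the union of the function fields of the curves $\mathbb G^{\sigma^i}$, $i\le0$, with inclusions given by the maps $\varphi^{\sigma^i}$. The functions $\pi^{\sigma^i}$ generate a copy of $\Lambda$, over which $\Lambda'$ is separable algebraic. Embed $\Lambda'$ in $\Omega$ over $\Lambda$. It is flat. It is also Galois over $k(\mathbb G)$, because separable isogenies are Galois. Hence $\Lambda^*=\Lambda'^*$ is Galois over $k(\mathbb G)$. ∎

## 4. Proof of Theorem D

**Proposition 5.** *Let $(\alpha,L)$ be non-special with tower $\Lambda$, and let $\eta\in\operatorname{Gal}(\Omega/L_1)$. If $\Lambda\cdot\eta\Lambda$ is flat, then $\eta x_0=x_0$.*

*Proof.* We have $\Lambda^*=(\Lambda\cdot\eta\Lambda)^*=\eta\Lambda^*$. Put $K_j=\operatorname{Aut}(\Lambda^*/L_j)$, so that $K_j\subset K_{j+1}=\alpha K_j\alpha^{-1}$.

Suppose $\eta x_0\ne x_0$. For $j\ge0$, the element $\eta_j=\alpha^{-j}\eta\alpha^j\in K_1$ fixes $L_{1-j}$ pointwise and moves $x_{-j}$. So $\eta_0,\dots,\eta_s$ have distinct restrictions to $L_{-s}$.

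Let $E$ be the compositum of the $K_1$-conjugates of $L_{-s}$. It is finite over $L_1$, so $E\subset\alpha^{-n}Z$ for some $n$. Let $T$ be the compositum of the fields $\alpha^jE$ for $j\ge0$. Then $L\subset T\subset\alpha^{-n}Z$, so $T$ is a stable rational function field, and $(\alpha,T)$ is non-special.

Each $\alpha^jE$ with $j\geq 0$ is preserved by $K_{1+j}\supset K_1$. Hence $K_1$ preserves $T$, $\alpha T$ and $\alpha^2T$. It induces at least $s+1$ distinct $k$-automorphisms of $T$. This contradicts Lemma 1. ∎

*Proof of Theorem D.* Suppose that no $r$ works. For each $r$, choose a counterexample over some $(k_r,\sigma_r)$, with $n>r$ minimal such that $f^{\lozenge n}\circ a=f^{\lozenge n}\circ b$. Put $f_r=f^{\sigma_r^{n-1}}$. For $i\ge-r$, put $x_i=f^{\lozenge(n-1+i)}\circ a$ and $y_i=f^{\lozenge(n-1+i)}\circ b$. Then
$$x_{i+1}=f_r^{\sigma_r^i}(x_i),\qquad y_{i+1}=f_r^{\sigma_r^i}(y_i),\qquad x_0\ne y_0,\qquad x_1=y_1. \tag{4}$$
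For $-r\le i\le0$, the locus of $(x_i,y_i)$ over $k_r$ is an irreducible plane curve of geometric genus at most $1$. Its degree in each variable is at most $d^{1-i}$, since it is a component of $f_r^{[i,1]}(X)=f_r^{[i,1]}(Y)$.

Take a nonprincipal ultraproduct over $r$. We obtain an algebraically closed field $k$ with an automorphism $\sigma$, a separable $f$ of degree $d$, and elements $x_i,y_i$ for all $i\in\mathbb Z$ that are transcendental over $k$ and satisfy (4).

The map $f$ is non-special. Indeed, an identity (1) amounts to finitely many polynomial equations and inequations in finitely many coefficients and their images under $\sigma$. By Łoś's theorem it would give such an identity for almost every $f_r$.

Each field $k(x_i,y_i)$ has genus at most $1$. This is because being geometrically integral of geometric genus at most $1$ is a constructible condition, over $\mathbb Z$, on the coefficients of a plane curve of bounded degree.

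Both $\Lambda=\bigcup k(x_i)$ and $\Lambda'=\bigcup k(y_i)$ are separable algebraic over $k(x_1)$. So their compositum lies in a separable closure $\Omega$ of $\Lambda$, and it is flat. The $k$-isomorphism $x_i\mapsto y_i$ extends to some $\eta\in\operatorname{Gal}(\Omega/L_1)$ with $\eta\Lambda=\Lambda'$ and $\eta x_0\ne x_0$. This contradicts Proposition 5. ∎

**Corollary 6.** *Specialness is unchanged by replacing $(f,\sigma)$ with $(f^{\lozenge m},\sigma^m)$ for $m\geq1$, or by extending $(k,\sigma)$ to a larger algebraically closed field with an automorphism.*

*Proof.* By §2 we may assume $f$ is separable. The systems $(\alpha,L)$ and $(\alpha^m,L)$ have the same hull, so Proposition 4(3) gives the first claim.

A special map clearly stays special over an extension. If $f$ is non-special, Theorem D says that every component of genus at most $1$ of any curve $f^{\lozenge n}(X)=f^{\lozenge n}(Y)$ lies in the curve $f^{\lozenge r}(X)=f^{\lozenge r}(Y)$. This property persists over extensions of $k$.

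The property fails for special maps. Given (1), there are $d^n$ translations $t$ of $\mathbb G$ with $\varphi^{\lozenge n}\circ t=\varphi^{\lozenge n}$. Each satisfies $f^{\lozenge n}\circ\pi\circ t=f^{\lozenge n}\circ\pi$, but at most $\deg(f^{\lozenge r}\circ\pi)$ of them preserve $f^{\lozenge r}\circ\pi$. ∎

## 5. Proof of Theorem C

We will use the fact that a separable extension of degree at most $D$ has at most $2^D$ intermediate fields. Each is determined by the set of embeddings that fix it.

**Proposition 7.** *There is $N_1=N_1(d)$ with the following property. Let $(\alpha,L)$ be non-special of degree $d$, and let $M$ be a field with $L_n\subset M\subset L_{-n}$ for some $n$. Then $L_{i+N_1}\subset M\subset L_i$ for some $i\in\mathbb Z$.*

*Proof.* Put $D=d^{2r+2}$.

*Step 1: if $j$ is the least integer with $L_j\subset M$, then $[M:L_j]\le D$.*

Choose $\eta\in\operatorname{Gal}(\Omega/M)$ that moves $x_{j-1}$. Put $a=x_{j-1-r}$, $b=\eta a$ and $W=k(a,b)$. The $(r+1)$-st skew-iterate of $f^{\sigma^{j-1-r}}$ takes the same value at $a$ and $b$, but its $r$-th skew-iterate does not. By Theorem D, $W$ has genus at least $2$. Since $[W:L_j]\le D$,
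$$e(W)\ge2\mu(W)\ge2\mu(L_j)/D.$$
Choose $l\le j-1-r$ with $M\subset L_l$. Both $L_l$ and $\eta L_l$ are rational and contain $M$. By Lemma 2,
$$e(W)\le e(L_l\cdot\eta L_l)\le e(L_l)+e(\eta L_l)-e(M)\le2\mu(M).$$
Hence $[M:L_j]=\mu(L_j)/\mu(M)\le D$.

*Step 2: $M\subset L_{j-N_1}$.*

Applying $\alpha^{-j}$, we may assume $j=0$. For a function field $E\supset L_0$, put $\partial E=L_0\cdot\alpha E$. The operation $\partial$ commutes with composita, and
$$[\partial E:L_0]\le[\alpha E:L_1]=[E:L_0].$$
The inequality is strict if $L_{-1}\subset E$.

Put $M_i=\partial^iM=L_0\cdot\alpha^iM$. Then $M_i=L_0$ if and only if $M\subset L_{-i}$. Let $\nu\ge0$ be the least such $i$. The fields $M_0,\dots,M_\nu$ are distinct, since a repetition would make the sequence reach $L_0$ earlier.

Put $h=2^D$ and $W_i=M_iM_{i+1}\cdots M_{i+h}$. Then $W_{i+1}=\partial W_i$ and $[W_0:L_0]\le D^{h+1}$. So $[W_{i+1}:L_0]=[W_i:L_0]$ for some $i<D^{h+1}$. For this $i$ we have $L_{-1}\not\subset W_i$, and Step 1 applied to $W_i$ gives $[W_i:L_0]\le D$.

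Hence two of the $h+1$ fields $M_i,\dots,M_{i+h}$ coincide. Therefore $\nu<i+h<D^{h+1}+h$, and we take $N_1=D^{h+1}+h$. ∎

*Proof of Theorem C.* The field $M=k(B(x))$ satisfies $L_n\subset M\subset L_0$. By Proposition 7, $L_j\subset M\subset L_i$ for some $0\le i\le j\le n$ with $j-i\le N_1$. Write $B(x)=B'(x_i)$ and $x_j=A'(B(x))$. The three identities follow. ∎

## 6. Proof of Theorem A

**Lemma 8.** *Let $G$ be separable and non-special of degree $d$, and let $E\subset E'$ be function fields with $[E':E]\le D$. At most $8^Ds(d)$ elements $w\in E'$ satisfy $E\subset k(G^{\lozenge2}(w))$.*

*Proof.* The fields $k(w)\supset k(G(w))\supset k(G^{\lozenge2}(w))$ lie between $E$ and $E'$, so there are at most $8^D$ possible triples. Two elements with the same triple differ by a Möbius map in $\Sigma(G)$. Apply Lemma 1. ∎

**Lemma 9.** *Let $(\alpha,L)$ and $(\beta,M)$ be systems in $\Omega$, with $(\alpha,L)$ non-special of degree $d$. Suppose there are an automorphism $\theta$ and an integer $m\ge1$ such that $\theta^jL=\alpha^{mj}L$ and $\theta^jM=\beta^{mj}M$ for all $j\in\mathbb Z$. Then $(\beta,M)$ is non-special, and for some $i$,*
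$$\alpha^{i+N_1}Z(\alpha,L)\subset Z(\beta,M)\subset\alpha^iZ(\alpha,L).$$

*Proof.* The field $LM$ is stable for the system $(\theta,L)$, so it has genus at most $1$. Thus $\bigcup_j\theta^{-j}(LM)$ is flat and contains both towers. The two systems therefore have the same hull $\Lambda^*$, and $(\beta,M)$ is non-special by Proposition 4(3).

Write $Z=Z(\alpha,L)$ and $Z'=Z(\beta,M)$. The automorphism $\theta$ preserves $\Lambda^*$. Both $\theta^jZ$ and $\alpha^{mj}Z$ are the largest Galois extension of $\theta^jL$ in $\Lambda^*$, so they are equal. Likewise $\theta^jZ'=\beta^{mj}Z'$.

By Proposition 4(1), $Z'\subset\theta^{-j}Z$ and $Z\subset\theta^{-j}Z'$ for large $j$. Hence $\alpha^{mj}Z\subset Z'\subset\alpha^{-mj}Z$. Apply Proposition 7 to $(\alpha,Z)$. ∎

**The attached pairs.** For separable non-special $f$, fix a system $(\alpha,k(x))$ realizing $(f,\sigma)$ and a generator $z$ of $Z(\alpha,k(x))$. Define $\pi_f$ and $F$ by $x=\pi_f(z)$ and $\alpha z=F(z)$. By Proposition 4, $\pi_f$ is Galois of degree at most $s$, the map $F$ is non-special, and $f\circ\pi_f=\pi_f^\sigma\circ F$. For $f=f_0^Q$ as in §2, take the pair $(\pi_{f_0},F_0)$ attached to $(f_0,\tau)$, and put $\pi_f=\pi_{f_0}$ and $F=F_0^Q$.

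Now let $f$ be non-special of separable degree $d$, and let $g$ be any nonconstant rational function. Let $C$ be a dominant curve with $(f^{\lozenge m},g^{\lozenge m})(C)=C^{\sigma^m}$.

**Step 1: reductions.** Corresponding projections of $C$ and $C^{\sigma^m}$ have equal separable and inseparable degrees. So the map $C\to C^{\sigma^m}$ has the same separable and inseparable degrees as $f^{\lozenge m}$, and also as $g^{\lozenge m}$. Hence these degrees agree for $f$ and $g$. By §2 we may assume that both maps are separable. We return to the general case in Step 4.

Let $(x,y)$ be a generic point of $C$. There is an automorphism $\theta$ of $\overline{k(x)}$ extending $\sigma^m$ with
$$\theta x=f^{\lozenge m}(x),\qquad\theta y=g^{\lozenge m}(y).$$
It preserves $\Omega=k(x)^{\rm sep}$. Let $q\in\mathcal Q$ be the inseparable degree of $k(x,y)/k(y)$ divided by that of $k(x,y)/k(x)$. Then $y'=y^{1/q}$ satisfies $k(y')^{\rm sep}=\Omega$. Moreover $\theta y'=g'^{\lozenge m}(y')$, where $g'=g^{(1/q)}$.

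Put $x_{mj+l}=\theta^j(f^{\lozenge l}(x))$ for $j\in\mathbb Z$ and $0\le l<m$. Then $x_{i+1}=f^{\sigma^i}(x_i)$. We can therefore identify $\Omega$, over $k$, with the field of the system fixed for $f$, in such a way that $\alpha^ix=x_i$. In the same way, $y'$ gives a system $(\beta,k(y'))$ realizing $(g',\sigma)$.

Lemma 9 applies with $L=k(x)$ and $M=k(y')$. So $g'$, and hence $g$, is non-special. This proves (c).

We may now choose $\beta$ by transport from the system fixed for $g$. Then $Z'=Z(\beta,M)$ has a generator $w$ with
$$y=\pi_g(w^q),\qquad\beta w=G'(w),\qquad\text{where }G'=G^{(1/q)}.$$

**Step 2: a finite set.** Write $z_i=\alpha^iz$, $Z_i=k(z_i)$ and $\lambda=\log_d\big(\mu(Z')/\mu(Z_0)\big)$. For each $j\in\mathbb Z$, Lemma 9 applied to $(\beta,\beta^jM)$ gives an integer $i_j$ with
$$Z_{i_j+N_1}\subset\beta^jZ'\subset Z_{i_j}. \tag{5}$$
Comparing values of $\mu$ gives $\lambda-N_1\le i_j-j\le\lambda$.

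Put $w_j=\alpha^{-j}\beta^jw$. The automorphism $\alpha^{-j}\beta^j$ fixes $k$ pointwise, so
$$k\big(G'^{\lozenge2}(w_j)\big)=\alpha^{-j}\beta^{j+2}Z',\qquad w_{j+1}=\alpha^{-1}\big(G'(w_j)\big).$$
By (5), every $w_j$ lies in the set
$$\mathcal W=\big\{u\in Z_{\lceil\lambda\rceil-N_1}\ :\ Z_{\lceil\lambda\rceil+N_1+2}\subset k\big(G'^{\lozenge2}(u)\big)\big\}.$$
By Lemma 8, $|\mathcal W|\le c$, where $c=8^{d^{2N_1+2}}s$. Let $N$ be any positive multiple of $c!$ depending only on $d$. In particular $N\ge\max(c,N_1,s)$.

**Step 3: proof of (b).** The map $u\mapsto\alpha^{-1}(G'(u))$ sends the finite set $\{w_j:j\in\mathbb Z\}$ onto itself, so it permutes that set. Hence $w_N=w_0$, that is, $\alpha^Nw=\beta^Nw$. Extend $\alpha$ to $\overline{k(x)}$. Then
$$\alpha^N(w^q)=G^{\lozenge N}(w^q),\qquad\alpha^Nx=f^{\lozenge N}(x),\qquad\alpha^Ny=g^{\lozenge N}(y). \tag{6}$$
The point $(\alpha^Nx,\alpha^Ny)$ is generic on $C^{\sigma^N}$. So the period of $C$ divides $N$.

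The inseparable degrees of the projections of $C$ determine $q$. Their separable degrees determine $\mu(M)/\mu(L)$, and hence $\lambda$. These data therefore determine $\mathcal W$ inside the system fixed for $f$. Since $C$ is the locus of $(x,\pi_g(w^q))$ with $w\in\mathcal W$, there are at most $c$ possibilities for $C$.

**Step 4: proof of (a).** Put $i=i_0$. By (5),
$$k(z_{i+N})\subset k(w)\subset k(z_i). \tag{7}$$
If the original maps have inseparable degree $Q>1$, we return to them by replacing $\alpha$ with $u\mapsto\alpha(u)^Q$. This replaces $z_j$ with $z_j^{Q^j}$. We also replace $w$ with $w^{Q^i}$ and $q$ with $q/Q^i$. Then (6) and (7) hold for the original $f,g,F,G,\sigma$.

By (7), $w=B(z_i)$ and $z_{i+N}=A(w)$ for rational functions $A,B$. Thus $F^{[i,i+N]}=A\circ B$, and
$$\alpha^Nw=B^{\sigma^N}(z_{i+N})=\big(B^{\sigma^N}\circ A\big)(w).$$
Raising this to the power $q$ and using (6) gives the second identity in (2). The map (3) sends $t=z_l$ to $(x,y)$, so it parametrizes $C$.

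Conversely, assume (2). Let $t$ be transcendental over $k$, and put $z_j=F^{[l,j]}(t)$ for $j\ge l$. Extend $\sigma^N$ to an automorphism $\theta$ of $\overline{k(t)}$ with $\theta t=z_{l+N}$. Then $\theta z_j=z_{j+N}$ for all $j\ge l$. For $w=B(z_i)$, the identities (2) give $\theta(w^q)=G^{\lozenge N}(w^q)$. So $\theta$ acts on the generic point $(\pi_f(z_0),\pi_g(w^q))$ of the curve (3) as $(f^{\lozenge N},g^{\lozenge N})$ does. Hence that curve is skew-periodic. ∎

## 7. Proof of Theorem B

By Corollary 6, we may pass to a skew-iterate and assume that $X$ has period $1$ while proving the product decomposition. Let $(a_1,\dots,a_n)$ be a generic point of $X$. Let $\theta$ be an automorphism of $\overline{k(a_1,\dots,a_n)}$ extending $\sigma$ with $\theta a_i=f_i(a_i)$. A *circuit* is a minimal set of indices whose coordinates are algebraically dependent over $k$.

We claim that a circuit meeting $I$ lies in $I$ and has at most two elements. Let the circuit be $\{1,\dots,v\}$, with $1\in I$ and $v\ge2$. The field $k'=\overline{k(a_3,\dots,a_v)}$ is preserved by $\theta$. The locus $C$ of $(a_1,a_2)$ over $k'$ is a dominant skew-invariant curve over $(k',\theta)$. By Corollary 6 and Theorem A(c), $2\in I$. The same argument applies to the other indices in the circuit.

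Suppose $v\ge3$. Then $a_1,a_2$ are algebraically independent over $k$, so $C$ is not defined over $k$. Take the tensor product over $k$ of $\nu$ copies of $k'$, with $\theta$ acting on every factor. It is a domain, and we extend the automorphism to an algebraic closure $k''$ of its fraction field. Distinct copies of $k'$ meet in $k$, so the $\nu$ copies of $C$ are distinct. They are all $(f_1,f_2)$-skew-invariant over $k''$, with the same separable and inseparable degrees. For large $\nu$ this contradicts Theorem A(b), and the claim follows.

In the matroid of algebraic dependence, two distinct indices lie in the same connected component exactly when they lie in a common circuit. By the claim, each component meeting $I$ lies in $I$ and has rank at most $1$. Rank is additive over components. So $X$ has the same dimension as the product of its projections to the components, and hence equals that product. This gives the decomposition.

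By Theorem A(c), the maps indexed by $I_j$ have common separable and inseparable degrees. Return to the original maps, and run Steps 1–3 of §6 on a generic point of $C_j$, with a single $\theta$ and with $x$ the first coordinate. The choice of $\alpha$ involves only $\theta$ and $x$. So (6) holds with the same $\alpha$ for every other coordinate $y$. Hence the period of $C_j$ divides $N(d_j)$. ∎

## 8. Applications

*Proof of Corollary E.* Let $Q,Q'$ be the inseparable degrees of $f,g$. Define commuting endomorphisms of $L=k(x)$ by
$$\alpha(u)=(u\circ f)^{1/Q},\qquad\gamma(u)=(u\circ g)^{1/Q'}.$$
Extend $\alpha$ to $\Omega$. By §2, $(\alpha,L)$ is a non-special system.

The stable rational function fields $M$ form at most $c'=2^{d^{N_1}+s}$ orbits under $\alpha$. Indeed, apply Lemma 9 with $\beta=\theta=\alpha$. After shifting $M$ by a power of $\alpha$, the field $Z'=Z(\alpha,M)$ lies between $\alpha^{N_1}Z$ and $Z=Z(\alpha,L)$. Moreover, $M$ is the fixed field of a group of $k$-automorphisms of $Z'$ that preserve $\alpha Z'$ and $\alpha^2Z'$. There are at most $s$ such automorphisms, so the bound follows.

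Each $\gamma^jL$ with $j\ge0$ is stable. Hence $\gamma^{j+m}L=\alpha^n\gamma^jL$ for some $j\ge0$, $1\le m\le c'$ and $n\in\mathbb Z$. Comparing values of $\mu$ gives $n\ge0$. Since $\gamma$ is injective and commutes with $\alpha$, we get $\gamma^mL=\alpha^nL$. So $\rho=\alpha^{-n}\gamma^m$ is an automorphism of $L$ that commutes with $\alpha$ and $\gamma$. It acts on $k$ by $c\mapsto c^{1/q}$, where $q=Q'^m/Q^n$.

Suppose $q=1$, as happens when $f$ and $g$ are separable. Then $\rho$ is a $k$-automorphism preserving $\alpha L$ and $\alpha^2L$. By Lemma 1 it has order $h\le s$. Thus $\gamma^{mh}=\alpha^{nh}$, which gives $g^{\circ mh}=f^{\circ nh}$. We choose $N\ge c's$ in §6.

Suppose $q\ne1$. Lang's theorem [L] says that $\nu\mapsto\nu^{-1}\mathrm{Frob}(\nu)$ is surjective on $\mathrm{PGL}_2(k)$, for any positive power $\mathrm{Frob}$ of the Frobenius. It follows that $L$ has a generator $t$ fixed by $\rho$. The elements $\alpha t$ and $\gamma t$ are then also fixed by $\rho$. So, in the coordinate $t$, the maps $f$ and $g$ are defined over $\{c:c^q=c\}$. In that coordinate, $\gamma^mt=\alpha^nt$ reads $g^{\circ m}=(f^{\circ n})^q$. ∎

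*Proof of Corollary F.* The first step is the standard Diophantine reduction, as in [GTZ, P3]. The maps and the two orbits are defined over a finitely generated field $K$. For each $n$, the curve $f^{\circ n}(X)=g^{\circ n}(Y)$ has infinitely many $K$-points. By Faltings' theorem [Fa], a curve of genus at least $2$ has only finitely many $K$-points. So our curve has a component of genus at most $1$.

The map $(f,g)$ sends such a component for $n+1$ to such a component for $n$. By König's lemma we can choose them compatibly. Their generic points $(x_{-n},y_{-n})$, with $x_0=y_0=x$, give systems $(\alpha,L)$ and $(\beta,L)$ for $f$ and $g$ whose towers have flat compositum.

The two systems therefore have the same hull, so both are non-special. They also have the same field $Z=\mathbb C(w)$. Write $\beta w=G(w)$ and $x=\pi(w)$. For $j\ge0$ we have $Z\subset\beta^{-j}Z\subset\bigcup_n\alpha^{-n}Z$. Proposition 7 gives integers $i_j$ with
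$$\alpha^{i_j+N_1}Z\subset\beta^{-j}Z\subset\alpha^{i_j}Z.$$
Comparing values of $\mu$ shows that $i_{j-2}-i_j$ is bounded.

For $j\ge2$, put $u_j=\alpha^{-i_j}\beta^{-j}w\in Z$. The field $\mathbb C(G^{\circ2}(u_j))=\alpha^{-i_j}\beta^{2-j}Z$ contains $\alpha^bZ$ for some $b$ independent of $j$. By Lemma 8, $u_j=u_{j'}$ for some $j<j'$. Applying the rational function $\pi\circ G^{\circ j'}$ to this equality gives
$$\beta^{j'-j}x=\alpha^nx,\qquad n=i_j-i_{j'}.$$
Here $n>0$, because $\alpha^nL=\beta^{j'-j}L\subsetneq L$. Hence $g^{\circ(j'-j)}=f^{\circ n}$. ∎
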